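# The best constant in Kahane's inequality for all large moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $p_*$ such that, for $p\ge p_*$ and every $1\le q\le p$, the best constant in the $L_p$–$L_q$ inequality for Rademacher sums in an arbitrary Banach space is the ratio of the corresponding Gaussian norms. Thus Kwapień's conjecture, that the vector and scalar constants coincide, holds for all $1\le q\le p$ outside a bounded set of exponents.

## 1. Introduction

Let $(\varepsilon_i)$ be independent symmetric signs. For $p\ge q>0$, let $K_{p,q}$ be the least constant such that
$$\Big(E\Big\|\sum\varepsilon_iv_i\Big\|^p\Big)^{1/p}\le K_{p,q}\Big(E\Big\|\sum\varepsilon_iv_i\Big\|^q\Big)^{1/q}$$
for all finite sequences in all Banach spaces. Let $C_{p,q}$ be the least constant for real coefficients. Write $\Gamma$ for a standard Gaussian variable and $\gamma_p=\|\Gamma\|_p$. The central limit theorem gives $\gamma_p/\gamma_q\le C_{p,q}\le K_{p,q}$.

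Dilworth and Montgomery-Smith [DM] showed that, up to absolute factors, the $L_p$ norm of a Rademacher sum equals its mean plus the largest $L_p$ norm of a scalar projection. So high moments are a scalar phenomenon, up to constants. A conjecture attributed to Kwapień asks for an exact statement: $K_{p,q}=C_{p,q}$. To my knowledge, the best previous results are as follows.

* Latała and Oleszkiewicz [LO1] proved $K_{2,1}=\sqrt2$, which gives the conjecture for $q\le1$, $q\le p\le2$. Kwapień, Latała and Oleszkiewicz [KLO] obtained $K_{4,2}=3^{1/4}$.
* Oleszkiewicz [Ol] proved that the vector and scalar constants are asymptotically equal as $p\to\infty$.
* The scalar constant is known when $p$ or $q$ is $2$ [Sz, Ha], when both are even [NO], and when $q=4$ [BMNO]; see also [GQ].
* For Gaussian sums, the analogous conjecture follows from the S-inequality [LO2].

I know of no pair $q<p$ with $p>4$ for which $K_{p,q}$ had been determined.

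**Theorem 1.** *There is an absolute constant $p_*$ such that*
$$K_{p,q}=C_{p,q}=\gamma_p/\gamma_q\qquad\text{for all }p\ge p_*,\quad 1\le q\le p.$$

In particular, for large $p$, Haagerup's sharp $L_p$–$L_2$ inequality holds in every Banach space, and $K_{p,1}=\sqrt{\pi/2}\,\gamma_p$. For general $q$ the theorem appears to be new even for scalars. The formula fails for every $q<1$ (see §6). The proof uses compactness and gives no numerical value of $p_*$. It does not settle the remaining cases with $p<p_*$ or $q<1$.

The main step is a monotonicity theorem.

**Theorem 2.** *There is an absolute constant $p_0$ such that, for every Rademacher sum $S$ in a Banach space, $p\mapsto(E\|S\|^p)^{1/p}/\gamma_p$ is nonincreasing on $[p_0,\infty)$.*

This is an entropy inequality. In §3 we prove it near scalar sums with small coefficients. In §§4–5 we show that any counterexample with large $p$ must be near such a sum. Section 6 treats small $q$.

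The use of identity (3) below goes back to [LO1, KLO]. Section 4 uses dual total correlation, as in [Aus], and is related in spirit to [ELS]. Splitting a perturbation according to its size, as in §3, is familiar from stability theory [DEFFL].

## 2. Preliminaries

The letters $c,C$ denote positive absolute constants, which may change from line to line. Let $\mu$ be the uniform measure on $\{-1,1\}^n$, with expectation $E$. Write $|\cdot|$ for the Euclidean norm and $\ell_t(x)=\langle t,x\rangle$. On the cube,
$$\Big\|\sum x_iv_i\Big\|=f(x):=\max_{t\in T}\ell_t(x)$$
for a finite set $T=-T\subset\mathbb R^n$. Call such an $f$ *admissible* if it is positive on the cube. It suffices to treat admissible $f$: add $\pm(\epsilon,0,\dots,0)$ to $T$ and let $\epsilon\to0$.

Put
$$\lambda=\sqrt p,\qquad w=f^p/Ef^p,\qquad \nu=w\mu,\qquad \mathsf H_p(f)=E_\nu\log w,$$
and let $e_p$ be the corresponding entropy for $|\Gamma|$. Differentiation gives
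$$p^2\frac d{dp}\log\frac{\|f\|_p}{\gamma_p}=\mathsf H_p(f)-e_p.\tag1$$
By Stirling's formula, $\frac d{dp}\log\gamma_p^p=\log\lambda+O(p^{-2})$ and
$$e_p=\log(\lambda^p/\gamma_p^p)+O(1/p)=\tfrac p2-\tfrac12\log2+O(1/p).\tag2$$

Let $x^i$ be $x$ with coordinate $i$ flipped, and put $D_iu=(u(x)-u(x^i))/2$. The operator $D_i$ is self-adjoint. Choose $t=t(x)\in T$ with $f(x)=\langle t,x\rangle$. Then
$$s_i:=x_it_i-D_if\ge0,\qquad \sum_iD_if=f-s,\quad\text{where } s=\sum_is_i.\tag3$$

We use Kahane's inequality and the following standard facts.

* *Contraction:* $\|\ell_y\|_r\le\|\ell_t\|_r$ if $r\ge1$ and all $|y_i|\le|t_i|$.
* *Gross's inequality* [Gr]: $\operatorname{Ent}_\mu(u^2)\le2\sum_iE(D_iu)^2$.
* *Hypercontractivity* [Bo]: $\|f\|_p\le\sqrt{(p-1)/(q-1)}\,\|f\|_q$ for $p\ge q>1$. Also $\|W+b\varepsilon\|_r^2\le\|W\|_r^2+(r-1)b^2$ for $r\ge2$ and real $W$ independent of $\varepsilon$.
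* *Stein's criterion* [CGS]: if $E[W_k\varphi(W_k)-\frac12\varphi'(W_k)]\to0$ whenever $\varphi,\varphi',\varphi''$ are bounded, then $W_k\to N(0,\frac12)$ in law.
* *Anticoncentration* [Es]: for independent signs $x_i$ with means in $[-\frac12,\frac12]$, we have $\mathbb P(|\sum b_ix_i|\le1)\le C(\sum\min(b_i^2,1))^{-1/2}$.

Finally, set
$$k_p=\frac{p^2}{2(p-1)},\qquad \bar r=1-\frac2p,\qquad A(\theta)=\frac{e^\theta-1}2-\frac{k_p}4(e^\theta-e^{\bar r\theta}).$$
Since $1-\bar r^2=2/k_p$,
$$-A(\theta)-A(-\theta)=\sum_{j\ge2}\frac{\theta^{2j}}{(2j)!}(\bar r^2+\dots+\bar r^{2j-2})\ge0.\tag4$$

**Lemma 3.** *Let $|a|=1$, $\kappa=\sum a_i^4$, $\delta=p^2\kappa$ and $M(r)=E|\ell_a|^r/\gamma_r^r$.*

*(a) If $p\ge8$, then $e^{-C\delta}\le M(p)\le1$.*

*(b) If $p\ge C$ and $\delta\le c$, then $\mathsf H_p(|\ell_a|)\le e_p-\delta/20$.*

*(c) If $1\le r\le R$, then $M(r)\ge1-C_R\kappa$.*

*Proof.* Let $\upsilon$ be uniform on $[-1,1]$, and let $\upsilon'$ have density $\frac34(1-y^2)$ there. The trapezoid formula says
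$$E\Phi(y+b\varepsilon)-E\Phi(y+b\upsilon)=\tfrac{b^2}3E\Phi''(y+b\upsilon').\tag5$$
Let $\mathcal W_k$ consist of the variables $W=\sum b_i\varepsilon_i+\sigma\Gamma$ with $|b_i|\le|a_i|$ and variance $v\in[1-k\sqrt\delta/p,1]$. Put $M_W(r)=E|W|^r/\gamma_r^r$.

Transfer variance continuously from $b\varepsilon_i$ to the Gaussian term. By (5), $E\Phi(W)$ changes at rate $\frac{b^2}6E\Phi''''(W')$, where $W'$ has $b\upsilon'$ in place of $b\varepsilon_i$. Doing this for each $i$, and conditioning on $|\upsilon'|$, gives for $r>4$
$$v^{r/2}-M_W(r)=\frac{r(r-2)}{12}\Big(\sum b_i^4\Big)\,\mathbb E'M_{W'}(r-4).\tag6$$
Here $\mathbb E'$ is an average over $W'\in\mathcal W_{k+1}$ that does not depend on $r$. In particular, $M_W(r)\le1$ for $r\ge4$.

(a) By (6), $1-\delta/12\le M(p)\le1$, which suffices when $\delta\le6$. Otherwise let $2k\le p<2k+2$, and let $(N_i)$ be multinomial with $k$ trials and probabilities $a_i^2$. Expanding the moment and using Jensen's inequality,
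$$M(2k)=E\prod_i\frac1{(2N_i-1)!!}\ge E\,3^{-\sum\binom{N_i}2}\ge3^{-\binom k2\kappa}.$$
Now use $\|\ell_a\|_p\ge\|\ell_a\|_{2k}$ and $\gamma_{2k}^p\ge c\gamma_p^p$.

(b) For $1\le k\le p/8$ let $A_k=\sup_{W\in\mathcal W_k}|M_W'(p-4k)|$. Since $|\log y|\le y+1/y$, we have $|M'_W(r)|\le C(M_W(r+1)+M_W(r-1))$, so $A_k\le C$. Differentiating (6) gives $A_k\le Ck\sqrt\delta/p+\delta A_{k+1}/12$. By iteration, $A_1\le C\sqrt\delta/p$. Also $M_W(p-4)=1+O(\sqrt\delta)$ on $\mathcal W_1$, again by (6).

Thus (6) and its derivative give $\log M(p)=-\delta/12$ and $pM'(p)/M(p)=-\delta/6$, each up to a factor $1+O(\sqrt\delta+1/p)$. By (1), $\mathsf H_p(|\ell_a|)-e_p=pM'(p)/M(p)-\log M(p)$.

(c) Let $\Psi(y)=e^{y^2/2}\int_y^\infty(|u|^r-\gamma_r^r)e^{-u^2/2}du$, so that $\Psi'=y\Psi-|y|^r+\gamma_r^r$. With $\ell^{(i)}=\ell_a-a_ix_i$,
$$E|\ell_a|^r-\gamma_r^r=\sum_ia_i^2\,E\big[\Psi'(\ell^{(i)}+a_i\upsilon)-\Psi'(\ell^{(i)}+a_i\varepsilon)\big].$$
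The concave part $-|y|^r$ of $\Psi'$ contributes a nonnegative amount. The second derivative of $y\Psi$ has polynomial growth, uniformly for $1\le r\le R$. By (5), this part contributes $O_R(\kappa)$. ∎

Applying (a) and contraction to the vector $(\min(|t_i|,1/\lambda))_i$ gives
$$\|\ell_t\|_p\le2\gamma_p\quad\Longrightarrow\quad\sum_i\min(pt_i^2,1)\le Cp.\tag7$$

## 3. The inequality near scalar sums

**Proposition 4.** *There are absolute constants $c_0,\epsilon_0\in(0,1)$ and $p_1$ with the following property. Let $p\ge p_1$ and let $f$ be admissible. Suppose that $a\in T$ has $|a|=1$ and maximizes either $|t|$ or $\|\ell_t\|_p$ over $T$. If*
$$\delta=p^2\sum a_i^4\le\epsilon_0\qquad\text{and}\qquad\omega=1-\frac{E|\ell_a|^p}{Ef^p}\le\epsilon_0,$$
*then $\mathsf H_p(f)\le e_p-c_0(\omega+\delta)$.*

*Proof.* We will choose a large absolute integer $L\ge4$, and then $\epsilon_0$ and $p_1$ in terms of $L$. Constants without a subscript $L$ do not depend on $L$.

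**Step 1: notation.** Write $\ell=\ell_a$, $\alpha=\lambda a$ and $\eta=\delta^{1/4}\ge\max|\alpha_i|$. There is a vector $\tilde a$ with
$$\langle t-a,\tilde a\rangle\le0\quad(t\in T),\qquad \tilde a_i=c_ia_i,\quad 1-C\alpha_i^2\le c_i\le1.\tag8$$
If $a$ maximizes $|t|$, take $\tilde a=a$. Otherwise take a multiple of the gradient at $a$ of the convex function $t\mapsto E|\ell_t|^p$, namely
$$c_i=E|\ell^{(i)}+a_i\upsilon|^{p-2}\big/E|\ell|^{p-2}.$$
The bounds on $c_i$ follow from convexity, $\|\ell^{(i)}\|_{p-2}^2\ge\|\ell\|_{p-2}^2-pa_i^2$, and $\|\ell\|_{p-2}^2\ge cp$. Put $\tilde\alpha=\lambda\tilde a$.

Define
$$z=\ell/\lambda,\qquad Z=f/\lambda,\qquad w_0=|\ell|^p/Ef^p,\qquad H=\log(w/w_0)\in[0,\infty],$$
$$\phi=e^{-H/L},\qquad\chi_1=1-\phi,\qquad g_1=\chi_1^2,\qquad\xi=2\phi-\phi^2-\phi^L.$$
Then $1=e^{-H}+\xi+g_1$, and
$$\omega=E_\nu(\xi+g_1),\qquad0\le\xi\le L\phi\chi_1,\qquad\xi H\le L^2g_1.\tag9$$
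Products containing $\xi$ or $e^{-H}$ are taken to be zero where $\ell=0$. By (2) and Lemma 3(a),
$$\log(\lambda^p/Ef^p)=e_p+O(\omega+\delta+1/p).\tag{10}$$

We consider edges $\{x,x^i\}$ of the cube. A star denotes the value at $x^i$. Note that $z-z^*=2\alpha_ix_i/p$. An edge is *inner* if $|z|,|z^*|\ge1/5$. On an inner edge, $w_0$ and $w_0^*$ are comparable, and we put
$$N=\max(w\phi,w^*\phi^*),\qquad j=\min(|H-H^*|,1).$$

**Step 2: the part weighted by $\xi$.** Let $R=f/|\ell|\ge1$, $p_L=p-p/L$, and
$$\zeta(R)=2R^{p_L}-R^{p-2p/L}-1.$$
Then $w_0\zeta=w\xi$, $\zeta(1)=0$, and $\zeta(R)-R^{p_L}$ is convex and nondecreasing on $[1,\infty)$.

On $\{\ell>0\}$ put $G=\ell\zeta(R)$ and $d=\zeta'(R)t+(\zeta(R)-R\zeta'(R))a$. Elsewhere put $G=0$. We have $\langle d,x\rangle=G$. Also $\langle d,\tilde a\rangle\le0$, by (8) and $\zeta\le(R-1)\zeta'$.

For $z\ge1/10$, put $\sigma_i=x_id_i-D_iG$ and $\sigma=\sum\sigma_i$. Since $\langle t,x^i\rangle\le f^*$,
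$$2\sigma_i=G^*-\langle d,x^i\rangle\ge\ell^*\big[\zeta(R^*)-\zeta(R)-\zeta'(R)(R^*-R)\big]\ge0.\tag{11}$$
Consequently,
$$\sum D_iG=G-\sigma,\qquad\sum\tilde a_ix_iD_iG\le\frac{\eta\sigma}\lambda,\qquad\sum\tilde\alpha_ix_iD_i\zeta\le\frac{\eta\sigma}\ell.\tag{12}$$
The last inequality uses $x_iD_iG=\ell x_iD_i\zeta+a_i\zeta^*$.

Fix a smooth $\vartheta:\mathbb R\to[0,1]$ that is $0$ for $z\le1/8$ and $1$ for $z\ge1/5$. Set
$$b(z)=\frac{2\vartheta(z)}{1+z},\qquad P=P(\ell)=b(z)w_0,\qquad\mathcal S=\lambda^{-1}E[P\sigma]\ge0.$$
Adding (11) at the two ends of an inner edge with $z>0$ gives
$$\lambda^{-1}(P\sigma_i+P^*\sigma_i^*)\ge cw_0\,p_L\big(R^{p_L-1}-(R^*)^{p_L-1}\big)(R-R^*)\ge cNj^2.$$
By the symmetry $x\mapsto-x$,
$$\sum_iE[Nj^2;\ \text{inner}]\le C\mathcal S.\tag{13}$$

Summation by parts in (12) gives
$$E\Big[G\sum\tilde a_ix_i(P-D_iP)\Big]\le\eta\mathcal S,\qquad\lambda^{-1}E\Big[G\Big(\sum D_iP-P\Big)\Big]=-\mathcal S.$$
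Only points with $z\ge1/10$ contribute. There $|P^{(k)}|\le C\lambda^kw_0/z$ for $k\le4$, and
$$D_iP=a_ix_iP'-a_i^2P''+\tfrac23a_i^3x_iP'''+O(\alpha_i^4w_0/z).$$
Let
$$\Xi=\delta+\Big|\sum(\tilde\alpha_i-\alpha_i)x_i\Big|+\Big|\sum\tilde\alpha_i\alpha_i^2x_i\Big|+\Big|\sum\alpha_i^3x_i\Big|.$$
Using $\langle\tilde a,a\rangle=1+O(\delta/p)$ and $Gw_0/\ell=w\xi$, we obtain
$$E[G(\ell P-P')]\le\eta\mathcal S+CE_\nu[\xi\Xi],$$
$$\lambda^{-1}E[G(\ell P'-P''-P)]\le-\mathcal S+CE_\nu[\xi\Xi].$$
Add these with weights $31/32$ and $1/32$. The left side becomes $\frac12E_\nu[\xi\,\Theta(|z|)]$, where
$$\Theta=p(z^2-1)B+\Theta_0+O(1/p),$$
$$B=\frac{31+1/z}{32}\,b,\qquad\Theta_0=-zB'+\frac{(z^2-1)b'-zb}{32}.$$
The function $\Theta_0$ is bounded and Lipschitz, and $\Theta_0(1)=1/2$. For $z\ge1/8$,
$$(z^2-1)B-2\log z\ge2(z-1-\log z)-\frac{(z-1)^2}{16z}\ge\frac{(z-1)^2}{2\max(1,z)},$$
while $B=0$ for $z\le1/8$. Hence $\Theta\ge2p\log z+1/3$ on $(0,\infty)$ when $p$ is large.

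It remains to bound the error. By (10), $w_0\le Ce^{\lambda|\ell|-p/2}$. So $w_0\mu\le C(\mu_++\mu_-)$, where $\mu_\pm\propto e^{\pm\lambda\ell}\mu$ are product probability measures. Under $\mu_\pm$, each sum in $\Xi$ has mean $O(\delta)$, and its squared coefficients sum to $O(\delta^{3/2})$. By (9) and the inequalities of Jensen and Hoeffding,
$$E_\nu[\xi\Xi]\le L^2E_\nu g_1+E_\nu[\phi\Xi^2]\le L^2E_\nu g_1+(E[w_0\Xi^{2L}])^{1/L}\le L^2E_\nu g_1+C_L\delta^{3/2}.$$
Combining these estimates with (9) and (10),
$$E_\nu[\xi(\log w-e_p)]\le-\tfrac17E_\nu\xi-\tfrac1{40}\mathcal S+C_LE_\nu g_1+C_L\delta^{3/2}.\tag{14}$$

**Step 3: a localized logarithmic Sobolev inequality.** Let $\chi_2$ be $0$ for $Z\le1/2$, $1$ for $Z\ge3/4$, and linear in $\log Z$ in between. Put $\chi=\chi_1\chi_2$ and $g=\chi^2$. We claim that
$$E_\nu[g\log w]+\operatorname{Ent}_\nu(g)\le k_pE_\nu g+CE_\nu g_1+\frac CL(\mathcal S+\delta).\tag{15}$$

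The left side is $\operatorname{Ent}_\mu(wg)$. Label each edge so that $\theta=\frac12\log(w/w^*)\ge0$. Direct calculation gives
$$2\big(D_i(\sqrt w\chi)\big)^2-k_pD_if\,D_i(wg/f)=\sqrt{ww^*}\big[A(\theta)g+A(-\theta)g^*+\tfrac12(\chi-\chi^*)^2\big].$$
By (4), this is at most
$$\mathcal K=\sqrt{ww^*}\big[\varrho(\theta)(g-g^*)+\tfrac12(\chi-\chi^*)^2\big],\qquad\varrho(\theta)=-A(-\theta).$$
For $\theta\ge0$ we have $|\varrho(\theta)|\le C\min(\theta,1)$ and $\varrho(\theta)=\varrho_0\theta+O(\theta^2)$, with $\varrho_0=\frac{p-2}{4(p-1)}>0$. By (3), $\sum_iE[D_if\,D_i(wg/f)]\le E_\nu g$. By Gross's inequality, it now suffices to bound $\sum_iE\mathcal K$ by the last two terms of (15).

Errors of the size
$$\mathcal R=\frac{wg_1}p\big(\min(\theta^2,1)+\alpha_i^2\big)1_{Z\ge1/2}+\frac NL(j^2+\alpha_i^4)1_{\rm inner}$$
are acceptable. Indeed, $1-e^{-2\theta/p}=2D_if/f\le2|t_i|/f$, so $\min(\theta,1)\le C\lambda|t_i|$ when $Z\ge1/2$. Since $\|\ell_t\|_p\le\|f\|_p\le2\gamma_p$, (7) and (13) give
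$$\sum_iE\mathcal R\le CE_\nu g_1+\frac CL(\mathcal S+\delta).$$

Because $\sqrt{ww^*}=we^{-\theta}$ and $|\chi_2-\chi_2^*|\le C\theta/p$, we have $\mathcal K\le\mathcal K'+C\mathcal R$, where
$$\mathcal K'=\sqrt{ww^*}\,(\chi_2^*)^2\big[\varrho(\theta)(g_1-g_1^*)+(\phi-\phi^*)^2\big].$$
Regard $g_1$ and $\zeta$ as functions of $H$, and let
$$\Upsilon(H)=e^H\frac{dg_1}{d\zeta}=\frac{2\chi_1}{L\,[2-2/L-(1-2/L)\phi]}.$$
Then $0\le\Upsilon\le2/L$ and $|\Upsilon'|\le C/L$. Define
$$\pi=2\varrho_0\chi_2^2\,\Upsilon(H)\frac{w_0}z1_{|z|\ge1/4},\qquad\mathcal L=\frac{\pi+\pi^*}2\,\tilde\alpha_ix_iD_i\zeta,$$
with $\mathcal L=0$ if $\pi=\pi^*=0$. The quantity $x_iD_i\zeta$ is the same at both ends of an edge. By symmetry and (12),
$$\sum_iE\mathcal L=2E\Big[\pi\sum_i\tilde\alpha_ix_iD_i\zeta;\ z\ge\tfrac14\Big]\le\frac CL\mathcal S.$$
So (15) follows once we check that $|\mathcal K'-\mathcal L|\le C\mathcal R$ on every edge.

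*Case 1: the edge is inner and $j=1$.* We have
$$|\phi-\phi^*|\le\frac{|H-H^*|}L\max(\phi,\phi^*),\qquad\sqrt{ww^*}\max(\phi,\phi^*)\le CNe^{-|H-H^*|/4}.$$
Hence $|\mathcal K'|\le CN/L$. Since $w_0\zeta\le2w\phi$, also $|\mathcal L|\le CN/L$.

*Case 2: $|z|,|z^*|\ge1/4$ and $j<1$.* From $\theta=\frac12(H-H^*)+\frac p2\log(z/z^*)$ we get
$$\varrho(\theta)=\varrho_0x_i\tilde\alpha_i/z+O(j+\alpha_i^2).$$
By the mean value theorem, $g_1-g_1^*=2e^{-H^\circ}\Upsilon(H^\circ)D_i\zeta$ for some $H^\circ$ between $H$ and $H^*$. Moreover,
$$2\varrho_0z^{-1}\sqrt{ww^*}\,(\chi_2^*)^2e^{-H^\circ}\Upsilon(H^\circ)=\tfrac12(\pi+\pi^*)+O\big(w_0(j+|\alpha_i|)/L\big),$$
and $w_0|D_i\zeta|\le CNj$. The square term in $\mathcal K'$ is at most $CNj^2/L^2$. Thus $|\mathcal K'-\mathcal L|\le CNj(j+\alpha_i^2)/L\le C\mathcal R$.

*Case 3: all other edges.* Now $|z|,|z^*|\le0.3$. If $Z\le1/2$, both terms vanish. Otherwise $\phi=|z/Z|^{p/L}\le0.6^{p/L}\le1/p$, and so $g_1\ge1/4$.

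If $\mathcal K'\ne0$, then $Z^*\ge1/2$. Hence $|\phi-\phi^*|\le C\,0.6^{p/L}(\theta+|\alpha_i|)$, and $|\mathcal K'|\le C\mathcal R$. If $\mathcal L\ne0$, then the edge is inner with $j<1$. Hence $\theta\le C$, $j\le C(\theta+|\alpha_i|)$ and $N\le Cw/p$. So $|\mathcal L|\le CN|\alpha_i|j\le C\mathcal R$. This proves (15).

**Step 4: summation.** Where $g_1\ne g$ we have $Z\le3/4$. By (10),
$$E_\nu[(g_1-g)(\log w-e_p)]\le-\tfrac p4E_\nu(g_1-g).$$
Next, $E[w_0\log w_0]=(1-\omega)(\mathsf H_p(|\ell|)+\log(1-\omega))$ and $E_\nu[He^{-H}]\le\omega$. Lemma 3(b) therefore gives
$$E_\nu[e^{-H}(\log w-e_p)]\le-\delta/21+\omega^2.$$
Fix $L$ so that $C/L\le1/100$ in (15). Add the last two estimates to (14) and (15), using (9) and $k_p\le e_p+1$. For small $\epsilon_0$ and large $p_1$,
$$\mathsf H_p(f)-e_p\le-\frac\delta{40}-\frac\omega7+\omega^2+C_LE_\nu\chi^2-\operatorname{Ent}_\nu(\chi^2).$$
By Jensen's inequality, $\operatorname{Ent}_\nu(\chi^2)\ge E_\nu\chi^2\,\log\big(E_\nu\chi^2/(E_\nu\chi)^2\big)$. So the last two terms together are at most $e^{C_L}(E_\nu\chi)^2\le e^{C_L}\omega^2$. Decreasing $\epsilon_0$ completes the proof. ∎

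## 4. The structure of a possible counterexample

In §§4–5 we suppose that $p\to\infty$ along a sequence, and that admissible functions $f$, in arbitrary dimensions, satisfy
$$\mathsf H_p(f)\ge e_p.\tag{16}$$
Let $X$ have law $\nu$. We write $\mathbf E$ for expectation over $X$ and any auxiliary randomness. Define
$$\theta_i=\frac{x_i}2\log\frac{w(x)}{w(x^i)},\qquad\tau_i=\tanh\theta_i,\qquad Y_i=\frac{pD_if}f=\frac p2(1-e^{-2x_i\theta_i/p}).$$
Here $\theta_i$ does not depend on $x_i$, and $\tau_i=\mathbf E[X_i\mid X_{\ne i}]$. By (3), $\sum Y_i=p-ps/f$. Put
$$J_i=\mathbf E[Y_i\mid X_{\ne i}]=\frac p2\Big(1-\frac{\cosh\bar r\theta_i}{\cosh\theta_i}\Big),\qquad\beta_i=\frac{k_p}pJ_i-(1-\operatorname{sech}\theta_i).$$
The quantity $\beta_i\cosh\theta_i$ is the series (4). It follows that
$$\tau_i^4\le C\beta_i,\qquad\tau_i^2\le CJ_i,\qquad J_i=(1-1/p)\tau_i^2+O(\beta_i).\tag{17}$$
In particular, $\mathbf E|\tau|^2\le Cp$.

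Call $i$ *small* if $|\theta_i|\le1$, and *large* otherwise. For small $i$, $|Y_i|\le C|\tau_i|$. For large $i$, we have $\beta_i\ge c$ and $\mathbf E[|Y_i|\mid X_{\ne i}]\le J_i+C\le C\beta_i$.

With $\partial_i=x_iD_i$, conditioning on $X_{\ne i}$ gives, for any function $\Psi$,
$$\mathbf E[(X_i-\tau_i)\Psi]=\mathbf E[(1-\tau_i^2)\partial_i\Psi],\qquad\mathbf E[(Y_i-J_i)\Psi]=\mathbf E[\tilde\tau_i\partial_i\Psi],\tag{18}$$
where $\tilde\tau_i=\frac p2\sinh(2\theta_i/p)\operatorname{sech}^2\theta_i=\tau_i+O(|\tau_i|^3)$.

**Proposition 5.** *Let $\mathcal D=ps/f+\sum\beta_i$. Under (16), $\mathbf E\mathcal D\to0$, and $|\tau|^2/p\to1$ in probability.*

*Proof.* **Step 1: revealing coordinates at random.** Give the coordinates independent uniform arrival times in $[0,1]$, independent of $X$. Let $S_u$ be the set of those that have arrived by time $u$, and let $\mathcal F_u$ record their arrival times and values. For $i\notin S_u$ put
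$$m_i^u=\mathbf E[X_i\mid\mathcal F_u]=\mathbf E[\tau_i\mid\mathcal F_u],$$
and put $m_i^u=0$ otherwise.

Let $h(u)$ be the relative entropy of the marginal of $\nu$ on $S_u$ with respect to the uniform measure, averaged over $S_u$. Thus $h(0)=0$ and $h(1)=\mathsf H_p(f)$. Let $I(y)=\frac{1+y}2\log(1+y)+\frac{1-y}2\log(1-y)$. The chain rule for entropy gives
$$h'(u)=\frac1{1-u}\mathbf E\sum_{i\notin S_u}I(m_i^u),\qquad h'(1)=\sum_i\mathbf EI(\tau_i).$$
By conditional Jensen, $h'$ is nondecreasing, and
$$V(u)=\frac1{1-u}\mathbf E\sum_{i\notin S_u}(\tau_i-m_i^u)^2$$
is nonincreasing. Since $I''\ge1$, we have $h'(1)-h'(u)\ge V(u)/2$.

Gross's inequality for $n=1$ says $I(\tau_i)\le1-\operatorname{sech}\theta_i$. Hence $h'(1)\le k_p-\frac12\mathbf E\mathcal D$. Put $\Delta=\int_0^1(h'(1)-h'(u))\,du$. By (2) and (16),
$$\Delta+\tfrac12\mathbf E\mathcal D\le k_p-e_p=\log2+\tfrac12(1-\log2)+o(1).\tag{19}$$
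In particular, $\mathbf E\mathcal D\le C$ and $V(u)\le C/u$. We will show that $\Delta$ alone exhausts the right side of (19).

Let $u_0=p^{-1/4}$, $U=S_{u_0}^c$, $m=m^{u_0}$, and
$$W=\lambda^{-1}\langle m,X-m\rangle,\qquad B=\lambda^{-1}\langle m,\tau-m\rangle.$$
Write $o_1(\lambda)$ for a random variable whose $L_1$ norm is $o(\lambda)$. We have $|\tau_U-m|^2=o_1(\lambda)$, so (17) gives
$$\sum_UJ_i=|m|^2+2\lambda B+o_1(\lambda).$$
Also $\sum_UY_i=(1-u_0)p+o_1(\lambda)$. Indeed, given $X$, the sum over small coordinates has variance at most $Cu_0|\tau|^2$, while the large coordinates and $ps/f$ contribute $O(1)$ in $L_1$.

Both $B$ and $\sum_U(Y_i-J_i)$ have conditional mean zero given $\mathcal F_{u_0}$. Therefore
$$|m|^2=(1-u_0)p+o_1(\lambda),\qquad\sum_U(Y_i-J_i)=-2\lambda B+o_1(\lambda).\tag{20}$$
Furthermore,
$$\mathbf E|\tau-m|^2=o(p),\qquad\mathbf E\sum m_i^4\le\mathbf E\sum\tau_i^4\le C.\tag{21}$$
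This already gives $|\tau|^2/p\to1$ in probability.

**Step 2: early times contribute $\log2$.** The sets $S=S_{u_0}$ and $S'=S_{2u_0}\setminus S_{u_0}$ are disjoint and have the same law. By convexity of $h$,
$$\int_0^{2u_0}(h'(1)-h'(u))\,du\ge h(2u_0)-2h(u_0).$$
The right side is the mutual information of $X_S$ and $X_{S'}$, averaged over $S,S'$.

Define $m'$ from $S'$ as $m$ was defined from $S$. By (20) and (21), the angle between $m$ and $m'$ tends to zero in probability. Let $\mathbf g$ be an independent standard Gaussian vector. The signs of $\langle\mathbf g,m\rangle$ and $\langle\mathbf g,m'\rangle$ are nonzero and equal with probability tending to one. Given $(\mathbf g,S,S')$, they are odd functions of $X_S$ and $X_{S'}$ respectively. They are therefore symmetrically distributed, because $\nu$ is symmetric. By data processing, the averaged mutual information is at least $\log2-o(1)$.

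**Step 3: the limit of $W$.** Let $\varphi,\varphi',\varphi''$ be bounded. For $i\in U$,
$$\partial_i\varphi(W)=\frac{m_i}\lambda\varphi'(W)+O(m_i^2/p).$$
Apply the two identities (18) conditionally on the arrival times, and sum over $U$. Using (20) and (21), we obtain
$$\mathbf E[(W-B)\varphi(W)]=\mathbf E\varphi'(W)+o(1),\qquad-2\mathbf E[B\varphi(W)]=\mathbf E\varphi'(W)+o(1).$$
Thus $\mathbf E[W\varphi(W)]=\frac12\mathbf E\varphi'(W)+o(1)$, and $W\to N(0,\frac12)$ in law.

**Step 4: later times contribute $\frac12(1-\log2)$.** Fix $u\in(0,1)$ and put $v=1-u$. We claim that
$$\liminf V(u)\ge\frac v{1+v}.\tag{22}$$
Split $W=W_1+W_2$, where $W_2$ contains the terms with $i\notin S_u$. The terms $m_i(X_i-m_i)/\lambda$ are bounded by $2/\lambda$. By (20) and (21), the sum of their squares tends to one in probability. Given $(X,\mathcal F_{u_0})$, they enter $W_2$ independently with probability $v/(1-u_0)$.

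By the central limit theorem, $(W,W_2-vW)$ converges to a pair of independent centered Gaussians with variances $1/2$ and $uv$. In this limit, $\operatorname{Var}(W_2\mid W_1)=v/(1+v)$.

Let $e$ be the restriction of $m$ to $S_u^c$, rescaled to length $\sqrt v$, or zero if that restriction vanishes. The scaling factor is asymptotic to $1/\lambda$ in probability, so $\max|e_i|\to0$ in probability. Put
$$\hat W=\langle e,X-m^u\rangle,\qquad\hat B=\langle e,\tau-m^u\rangle,\qquad W_3=\langle e,m^u-m\rangle.$$
Then $W_2-\hat W-W_3\to0$ in probability, and $\mathbf E\hat B^2\le v^2V(u)$. By (18), $\mathbf E[(\hat W-\hat B)\hat W]\le v$, so $\hat W$ is bounded in $L_2$. By (18) and (21),
$$\mathbf E[(\hat W-\hat B)\varphi(\hat W)]=v\,\mathbf E\varphi'(\hat W)+o(1).\tag{23}$$

Pass to a subsequence that realizes the liminf in (22) and on which all these variables converge jointly in law. Keep their names for the limits.

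Before the limit, $\mathbf E[\hat W\mid\mathcal F_u]=0$, and $W_1,W_3$ are $\mathcal F_u$-measurable. Uniform integrability gives $E[\hat W\mid W_1,W_3]=0$ in the limit. Hence
$$E\hat W^2=E\operatorname{Var}(W_2\mid W_1,W_3)\le\frac v{1+v}.$$
By truncation, the limiting form of (23) extends to $\varphi(y)=y$. Therefore
$$-E[\hat W\hat B]=v-E\hat W^2\ge\frac{v^2}{1+v}.$$
Cauchy–Schwarz gives $E\hat B^2\ge v^3/(1+v)$, and Fatou's lemma proves (22).

By Step 2, (22) and Fatou's lemma again,
$$\liminf\Delta\ge\log2+\frac12\int_0^1\frac v{1+v}\,dv=\log2+\frac12(1-\log2).$$
Now (19) forces $\mathbf E\mathcal D\to0$. ∎

## 5. Proof of Theorem 2

By (1), it suffices to contradict (16). Normalize $\|f\|_p=\gamma_p$ and put $Z=f/\lambda$. By (2), $\log w=p\log Z+e_p+O(1/p)$, so
$$p\,\mathbf E\log Z\ge-o(1).\tag{24}$$
We have $\nu(Z\le y)\le y^pe^{p/2}$, and hypercontractivity gives $\mathbf EZ^p\le Ew^2\le3^p$. Thus, for an absolute constant $K$,
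$$\mathbf E\big[1+|\log Z|;\ |\log Z|>K\big]\le e^{-p}.\tag{25}$$

**Step 1: a pointwise bound.** We claim that, where $|\log Z|\le K+1$,
$$Q:=p/Z^2-|\tau|^2\ge-C(\mathcal D+1/p).\tag{26}$$
Put $\bar t=pt(x)/f(x)$, so that $x_i\bar t_i=Y_i+ps_i/f$. For small $i$,
$$|\tau_i|-C\tau_i^2/p-ps_i/f\le|\bar t_i|\le C|\tau_i|+ps_i/f.\tag{27}$$
Let $y_i=\min(|\bar t_i|,|\tau_i|)$. There are at most $C\mathcal D$ large coordinates, and $|\tau_i|^3/p\le\tau_i^4+\tau_i^2/p^2$. Hence
$$\sum y_i^4\le C\mathcal D,\qquad|y|^2\ge(1-C/p^2)|\tau|^2-C\mathcal D.\tag{28}$$
Since $\|\ell_t\|_p\le\gamma_p$, contraction and Lemma 3(a) give, for $y\ne0$,
$$p/Z^2\ge|y|^2\exp(-Cp\mathcal D/|y|^4).$$
If $|y|^2\ge p/Z^2$, then $|y|^2\ge cp$, and this implies $|y|^2\le p/Z^2+C\mathcal D$. Otherwise the same bound is trivial. With (28), this proves (26).

Proposition 5, (25) and (26) give $\mathbf E(\log Z)_+\to0$. By (24), $Z\to1$ in probability.

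**Step 2: one functional carries almost the whole moment.** Choose a smooth $\psi\ge0$, supported in $[-K-1,K+1]$, with $\psi(u)=2u/(1-e^{-2u})$ on $[-K,K]$. Then $\psi(0)=\psi'(0)=1$. Evaluate $\psi$ and its derivatives at $\log Z$. We have
$$\partial_i\psi=\psi'\theta_i/p+O(\theta_i^2/p^2),\qquad\tilde\tau_i\theta_i=\tau_i^2+O(\tau_i^4),\qquad|\tilde\tau_i|\theta_i^2\le C\tau_i^2.$$
Sum the second identity in (18) with $\Psi=\psi$. By (17) and Proposition 5,
$$p\,\mathbf E\psi=\mathbf E[|\tau|^2\psi_p]+o(1),\qquad\text{where }\psi_p=\psi+(\psi'-\psi)/p.$$
Using (24), (25) and $Z\to1$, we deduce
$$\begin{aligned}\mathbf E[Q\psi_p]&=p\,\mathbf E[\psi\,(Z^{-2}-1)]+\mathbf E[Z^{-2}(\psi'-\psi)]+o(1)\\&=-2p\,\mathbf E\log Z+o(1)\le o(1).\end{aligned}$$
On the support of $\psi$ we have $|Q|\le C(p+\mathcal D)$, so the region $|\log Z|>K$ contributes $o(1)$. On its complement, $c\le\psi_p\le C$. Therefore (26) implies $Q\to0$ in probability.

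Choose points $x$ at which $\mathcal D\to0$, $Z\to1$ and $Q\to0$, and put $b=t(x)$. Eventually these points have no large coordinates. Since $\bar t=\lambda b/Z$, (27) and (28) give
$$p^2\sum b_i^4\to0,\qquad|b|^2\ge1-o(1/p).$$
By Lemma 3(a) and $|\ell_b|\le f$, we get $|b|=1+o(1/p)$ and $E|\ell_b|^p/Ef^p\to1$.

**Step 3: the maximizing functional.** Let $a$ maximize $\|\ell_t\|_p$ over $T$. Then also $E|\ell_a|^p/Ef^p\to1$. Thus $|\ell_a/f|^p$ and $|\ell_b/f|^p$ tend to one in $\nu$-probability. Since $Z\to1$,
$$\lambda\min(|\ell_{a-b}|,|\ell_{a+b}|)=\lambda\big||\ell_a|-|\ell_b|\big|\to0\tag{29}$$
in $\nu$-probability.

Let $\mu_b\propto e^{\lambda\ell_b}\mu$. This is a product measure with normalizing constant $e^{p/2+o(1)}$, and its coordinate means tend uniformly to zero. Under $\mu_b$, the variable $\ell_b-\lambda$ is bounded in $L_2$. On $\{|\ell_b-\lambda|\le k\}$, for fixed $k$,
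$$w\ge|\ell_b|^p/\gamma_p^p\ge c_ke^{\lambda\ell_b-p/2}.$$
Hence (29) also holds in $\mu_b$-probability.

Replacing $a$ by $-a$ if needed, assume $\sum_{a_ib_i\ge0}b_i^2\ge|b|^2/2$. Anticoncentration gives $\mu_b(\lambda|\ell_{a+b}|\le1)\le C/\lambda$. So $\lambda\ell_{a-b}\to0$ in $\mu_b$-probability. Applying the Paley–Zygmund inequality to its symmetrization gives $\lambda|a-b|\to0$.

Consequently $|a|\to1$ and $p^2\sum a_i^4\to0$. After rescaling to $|a|=1$, Proposition 4 applies and gives $\mathsf H_p(f)<e_p$. This contradicts (16). ∎

## 6. Proof of Theorem 1

Take $p_0\ge\max(p_1,8)$ in Theorem 2. We need an estimate of the type proved in [Ol]. We include a short entropy proof, similar to arguments in [Aug].

**Lemma 6.** *If $F=\max_{t\in T}\ell_t$ with $T=-T$ finite, then*
$$\|F\|_p\le2EF+\sqrt{p/e}\,\max_{t\in T}|t|.$$

*Proof.* We may assume $F\not\equiv0$. Let $X$ have law proportional to $F^p\mu$. Put $\mathsf H=\mathsf H_p(F)$ and $m_i=\mathbf E[X_i\mid X_1,\dots,X_{i-1}]$. The chain rule gives $\mathsf H=\sum\mathbf EI(m_i)\ge\frac12\mathbf E|m|^2$.

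The martingale differences $X_i-m_i$ lie in $[-2,2]$. Replace them by $2\varepsilon_i$, from the last to the first. By convexity, $\mathbf EF(X-m)\le2EF$. Therefore
$$\|F\|_p=e^{\mathbf E\log F(X)-\mathsf H/p}\le e^{-\mathsf H/p}\Big(2EF+\sqrt{2\mathsf H}\max_T|t|\Big).$$
Finally, $\sqrt{2\mathsf H}\,e^{-\mathsf H/p}\le\sqrt{p/e}$. ∎

Put $\Lambda(r)=\log(\|f\|_r/\gamma_r)$. Suppose Theorem 1 fails. Then there are sequences of admissible $f$ and exponents $p\to\infty$, $1\le q<p$, with $\Lambda(p)>\Lambda(q)$. By Theorem 2, $q<p_0$.

**Step 1: $f$ is nearly scalar.** Normalize $\|f\|_p=\gamma_p$. Then $\|f\|_q<\gamma_q$. So every fixed moment of $f$ is bounded, and $\max_T|t|\le C$.

Let $t'$ retain the coordinates of $t$ with $|t_i|\le p^{-1/4}$. Then $\sum|t_i-t_i'|\le Cp^{1/4}$. Apply Lemma 6 to $\max_T\ell_{t'}$. Since $\gamma_p\sim\sqrt{p/e}$, some $t\in T$ has $|t'|\ge1-o(1)$. The central limit theorem and the moment bounds give
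$$\begin{aligned}\gamma_q^q>Ef^q\ge E|\ell_t|^q&=E\big||t'|\Gamma+\ell_{t-t'}\big|^q+o(1)\\&\ge|t'|^q\gamma_q^q+cE\min(\ell_{t-t'}^2,1)+o(1).\end{aligned}$$
The last inequality holds because $y\mapsto E\big||t'|\Gamma+y\big|^q$ is even and convex, with second derivative bounded below near zero.

It follows that $|t'|\to1$, that $\ell_{t-t'}\to0$ and $f-|\ell_t|\to0$ in probability, and hence that $f\to|\Gamma|$ in law and in all moments.

Let $a$ maximize $|t|$ over $T$. Then $|a|\ge1-o(1)$, $|\ell_a|\le f$ and $Ef^2\to1$. So $f-|\ell_a|\to0$ in $L_2$, and hence in every $L_r$. Rescale so that $|a|=1$. Since $E\ell_a^4=3-2\sum a_i^4$, we have
$$\kappa=\sum a_i^4\to0,\qquad d_r:=Ef^r-E|\ell_a|^r\to0,$$
uniformly for $r$ in bounded subsets of $[1,\infty)$.

**Step 2: linear estimates.** By Lemma 3, far enough along the sequence,
$$\Lambda(p_0)\le Cd_{p_0},\qquad\Lambda(r)\ge cd_r-C\kappa\quad(1\le r\le p_0+1).\tag{30}$$
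Theorem 2 gives $\Lambda(p_0+1)\le\Lambda(p_0)$, so $d_{p_0+1}\le C(d_{p_0}+\kappa)$. Also
$$d_r=r\int_0^\infty y^{r-1}\mu(|\ell_a|\le y<f)\,dy.$$
Hence $d_{p_0}\le\epsilon d_{p_0+1}+C_\epsilon d_q$ for every $\epsilon>0$. Choosing $\epsilon$ small and using (30), we conclude that
$$\Lambda(p_0)\le C(d_q+\kappa).\tag{31}$$

Fix $P\ge2p_0$. Far enough along the sequence, Proposition 4 applies at every exponent $r\in[p_0,P]$. Put $\omega_r=d_r/Ef^r$. Lemma 3(a) gives $r\Lambda(r)\le-\log(1-\omega_r)\le2\omega_r$. By (1) and Proposition 4,
$$\Lambda'(r)\le-\frac{c_0}{2r}\Lambda(r)-c_0\kappa.$$
Integrating and using (31),
$$\Lambda(P)\le C(p_0/P)^{c_0/2}(d_q+\kappa)-\tfrac14c_0P\kappa.$$
The constants here do not depend on $P$. Choose $P$ to be a sufficiently large absolute constant. Then (30) gives $\Lambda(P)\le\Lambda(q)$.

Eventually $p\ge P$, and Theorem 2 gives $\Lambda(p)\le\Lambda(P)\le\Lambda(q)$. This contradiction proves Theorem 1. ∎

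**Remark (the range of $q$ is sharp).** Let $0<q<1\le p$, let $n$ be even, and put $W_n=n^{-1/2}\sum_{i\le n}\varepsilon_i$. Then
$$\gamma_q^q-E|W_n|^q=c_q\int_0^\infty\big(\cos^n(u/\sqrt n)-e^{-u^2/2}\big)u^{-1-q}\,du.$$
The range $u\le\pi\sqrt n/2$ contributes $O(1/n)$. Beyond it, the Gaussian term is negligible and the cosine term is nonnegative. The interval $|u-\pi\sqrt n|\le1$ contributes at least a constant times $n^{-(1+q)/2}$, which dominates $1/n$. By Lemma 3(c), $\|W_n\|_p\ge\gamma_p-O(1/n)$. Thus $C_{p,q}>\gamma_p/\gamma_q$ for every $q<1$.
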